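\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\fk}{\mathfrak}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}

\title[Uniformization and hyperbolic planes]{Uniformization beyond the curvature bound and closures of hyperbolic planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $M$ be a closed smooth Riemannian manifold with sectional curvature at most $-1$. We show that all totally geodesic planes of curvature $-1$ in $M$ lie in finitely many closed totally geodesic locally symmetric submanifolds. This extends the closure theorem of Ratner and Shah to these planes, with no hypothesis of pinching, analyticity, or codimension. We deduce that such submanifolds are the only obstruction to uniformizing the universal cover of $M$ with an exponent larger than the one given by the curvature bound.
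\end{abstract}
\maketitle

\section{Introduction}

This paper concerns two questions about a closed Riemannian manifold $M$ with sectional curvature at most $-1$. The first is how far the uniformization procedure of Bonk, Heinonen, and Koskela \cite{BHK} can be pushed on the universal cover of $M$. The second, to which the first reduces, is how a totally geodesic hyperbolic plane can sit inside $M$. We will see that both are governed by finitely many locally symmetric submanifolds.

We start with the terminology needed for the first question. Throughout the paper $M$ is closed and connected, its metric is $C^\infty$ with sectional curvature at most $-1$, and $X$ is its universal cover. Distances in $X$ are written $|xy|$. A \emph{density} is a continuous function $\rho:X\to(0,\infty)$, and $\ell_\rho(\sigma)=\int_\sigma\rho\,ds$.

\begin{defn}
A density $\rho$ is \emph{$\e$-Harnack} if $\rho(x)\le e^{\e|xy|}\rho(y)$ for all $x,y\in X$. It is a \emph{Gehring--Hayman density}, or \emph{GH-density}, with constant $C$ if $\ell_\rho(\gamma)\le C\ell_\rho(\sigma)$ whenever a geodesic $\gamma$ and a rectifiable curve $\sigma$ have the same endpoints.
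\end{defn}

The main examples of $\e$-Harnack densities are $\rho_{\e,b}=e^{-\e b}$, where $b$ is a Busemann function or the distance from a point. When $\rho_{\e,b}$ is a GH-density it deforms $X$ into a uniform metric space \cite[Theorem 1.4]{Bu1}. Butler proved that all of these uniformizations are quasim\"obius to one another \cite[Theorem 1.9]{Bu2}, which leaves the problem of finding the exponents $\e$ that can be used. Small exponents work on any Gromov hyperbolic space \cite[Theorem 5.1]{BHK}, and $\e=1$ works on CAT$(-1)$ spaces \cite[Theorem 1.10]{Bu1}. In constant curvature $-1$ no larger exponent works \cite{RSZ}. Our first theorem identifies all closed manifolds for which this happens.

\begin{defn}
A \emph{hyperbolic plane} in $M$ is a totally geodesic isometric immersion $\Hy^2\to M$, where $\Hy^2$ has curvature $-1$. A \emph{symmetric submanifold} is a totally geodesic isometric immersion $M'\to M$ of a closed connected locally symmetric manifold of dimension at least two whose maximal sectional curvature is $-1$.
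\end{defn}

A symmetric submanifold is thus covered by a real, complex, quaternionic, or Cayley hyperbolic space.

\begin{thm}\label{dichotomy}
Exactly one of the following holds.
\begin{enumerate}
\item There are $\e>1$ and $C\ge1$ such that every $\e$-Harnack density on $X$ is a GH-density with constant $C$.
\item $M$ contains a symmetric submanifold.
\end{enumerate}
In the second case $\rho_{\e,b}$ is not a GH-density for any $\e>1$ and any $b$.
\end{thm}

Known results on visual metrics show without much difficulty that (1) fails exactly when $M$ contains a hyperbolic plane. This plane comes from a compactness argument, and there is no evident reason for its closure to be a manifold. The next theorem is our main result.

\begin{thm}\label{planes}
There are finitely many symmetric submanifolds of $M$ such that every hyperbolic plane in $M$ lies in one of them.
\end{thm}

\begin{cor}\label{closures}
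The closure of every hyperbolic plane in $M$ is the image of a symmetric submanifold. Moreover $M$ is locally symmetric if it contains a dense hyperbolic plane, or infinitely many maximal closed totally geodesic submanifolds of constant curvature $-1$ and dimension at least two.
\end{cor}

Here a submanifold is \emph{maximal} if it lies in no larger closed totally geodesic immersed submanifold other than $M$.

For locally symmetric $M$ the statement on closures is due to Ratner, Shah, and Payne \cite{Ra,Sh,Pa}. Filip, Fisher, and Lowe conjectured closure and finiteness theorems in variable negative curvature \cite[Section 4.2]{FFL}. They proved the finiteness theorem for hypersurfaces in real analytic manifolds, and the closure theorem in that setting with restrictions on the dimension. Lowe \cite{Lo} had treated hypersurfaces under assumptions on the topology and curvature of $M$. Corollary \ref{closures} gives both conclusions at the upper curvature bound, for smooth metrics and in every codimension. Another close precedent is the rank rigidity theorem of Hamenst\"adt \cite{Ha}, which obtains local symmetry when \emph{every} geodesic carries a parallel field of planes of curvature $-1$. Theorem \ref{planes} starts from a single surface instead. We make no claim about submanifolds that do not realize the curvature bound, or about singular CAT$(-1)$ spaces.

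The main difficulty is that no group acts transversally to the planes. We recover one from the tangent spaces, in the sense of Zariski, of a closed invariant set of planes. The curvature bound forces these spaces to contain a simple Lie algebra of vector fields, so that the set is homogeneous to infinite order along these fields even if it is transversally a Cantor set. This is enough to run Ratner's drift argument together with the entropy argument of Margulis and Tomanov \cite{MT}. We pass from measures to closed sets by the method of Eskin, Mirzakhani, and Mohammadi \cite{EMM}. The construction of a Lie algebra from invariant tensors follows an idea familiar from work on Anosov flows with smooth splittings \cite{BFL}.

Section \ref{sec:frames} collects preliminary results on frame flows. In Section \ref{sec:formal} we construct the Lie algebra, and in Section \ref{sec:measures} we use it to study invariant measures. The main theorems are proved in Section \ref{sec:main}.

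\section{Frame flows}\label{sec:frames}

\subsection{Definitions}
Let $F_m$ be the bundle of orthonormal frames $(e_0,\dots,e_{m-1})$ over $M$, with its natural metric $d$. The frame flow $a_t$ is parallel transport along the geodesic tangent to $e_0$. We write flows on the right and denote the generator of $a_t$ by $A$. For $\zeta\in TF_m$ let $J_\zeta$ be its projection to $TM$ and let $\nabla_\zeta e_i$ be the covariant derivative of $e_i$. Along $t\mapsto Da_t\zeta$ these satisfy
\begin{equation}\label{jacobi}
J'=\nabla e_0,\qquad (\nabla e_i)'=R(e_0,J)e_i .
\end{equation}

There is a continuous invariant splitting $TF_m=E^s\oplus E^c\oplus E^u$ \cite{BP}. The bundle $E^c$ is spanned by $A$ and the fibers of $F_m\to F_1$, and $Da_t$ is isometric on it. The curvature bound gives
\begin{equation}\label{rates}
\|Da_t|_{E^s}\|\le Ce^{-t},\qquad \|Da_{-t}|_{E^u}\|\le Ce^{-t}\qquad(t\ge0).
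\end{equation}
We write $E^{cs}=E^c\oplus E^s$ and $E^{cu}=E^c\oplus E^u$. The stable manifolds tangent to $E^s$ are denoted $W^s(x)$. A vector field $\xi$ on an invariant set has \emph{weight} $j$ if $(a_t)_*\xi=e^{jt}\xi$, that is, if $[\xi,A]=j\xi$. All invariant measures will be probability measures.

A map defined on a subset of a manifold is \emph{smooth} if it is locally the restriction of a smooth map. For a unit vector $v$ with geodesic $\gamma$, let $D(v)$ be the set of $w\perp v$ whose parallel translates satisfy $R(\gamma',w)\gamma'=w$ at all times. For large $T$ this is the kernel of the nonnegative form $\int_{-T}^T\langle R(\gamma',w)\gamma'-w,w\rangle\,dt$. Thus $\dim D$ is upper semicontinuous, and $D$ is smooth on any set on which its dimension is constant.

\begin{lem}\label{extremal}
\begin{enumerate}
\item If $w_1,w_2,w_3\in D(v)$ then $\langle R(v,w_1)w_2,w_3\rangle=0$.
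\item At almost every point for an invariant measure on $F_m$, each vector $\zeta$ in the Oseledets space of exponent $\pm1$ satisfies $J_\zeta\in D(e_0)$ and $\nabla_\zeta e_0=\pm J_\zeta$.
\end{enumerate}
\end{lem}

\begin{proof}
For $w\in D(v)$ the plane spanned by $v$ and $w$ maximizes the sectional curvature, so $R(v,w)w=-|w|^2v$. The trilinear form in (1) is therefore alternating, and it vanishes by the first Bianchi identity.

Stable Jacobi fields satisfy $J'=-\mathcal UJ$ with $\mathcal U\ge1$ symmetric. The sum of the exponents on the Oseledets bundle of exponent $-1$ is minus the integral of the trace of $\mathcal U$ on the corresponding subspace. Hence $\mathcal U=1$ on this subspace along almost every orbit, and $J=e^{-t}w$ with $w$ parallel. The Jacobi equation gives $w\in D(e_0)$. The case of exponent $1$ is symmetric.
\end{proof}

\subsection{Tangent spaces}
For a subset $Y$ of a manifold, let $T_yY$ be the common kernel of $df_y$ over all smooth $f$ that vanish on $Y$ near $y$. By choosing such functions with independent differentials we see that, near $y$, the set $Y$ lies in a submanifold $\Sigma$ with $T_y\Sigma=T_yY$. Thus $\dim T_yY$ is upper semicontinuous, and where it is locally constant $TY=T\Sigma|_Y$ is a smooth bundle.

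A smooth section of $TY$ acts as a derivation on smooth functions on $Y$. The bracket of two sections is therefore a well-defined section. Smooth maps that agree on $Y$ have the same differential on $TY$. Finally, complete vector fields whose flows preserve a closed set, and which satisfy the relations of a Lie algebra on that set, integrate to an action of the simply connected group on it.

\subsection{The space of planes}
Let $\Omega\subset F_2$ be the compact set of frames tangent to hyperbolic planes. Let $B$ generate parallel transport in the direction $e_1$, let $\Theta$ generate the rotation of $e_0$ toward $e_1$, and put $U^\pm=B\pm\Theta$. The flows of these fields preserve $\Omega$. On $\Omega$ the fields $U^\pm$ have weights $\pm1$ and $[U^+,U^-]=-2A$. Together with $A$ they span the Lie algebra $\fk l$ of an action of $L=\mathrm{PSL}_2(\R)$ on $\Omega$, whose differential acts on $T\Omega$.

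Let $u_s$ be the flow of $U^+$, so that $u_sa_t=a_tu_{se^t}$, and let $P\subset L$ be generated by $a_t$ and $u_s$. By the Mautner lemma an ergodic $P$-invariant measure is ergodic for $a_t$.

\begin{lem}\label{two ends}
Let $\zeta\in T_x\Omega\cap E^s$ and $s\ne0$. If $Du_s\zeta\in E^{cs}+\fk l$ then $\zeta\in\R U^-$. If $Du_s\zeta\in E^s$ then $\zeta=0$.
\end{lem}

\begin{proof}
For $g\in L$ take the component of $J_{Dg\zeta}$ normal to the plane. This depends only on the base point of $g$ in $\Hy^2$, and it defines a normal field $J^\perp$ that is a Jacobi field along every geodesic. Let $\omega\ne\omega'$ in $\p\Hy^2$ be the forward endpoints of $x$ and $xu_s$. The subgroup generated by $A$ and $U^-$ is transitive on the frames with a given forward endpoint. It preserves $T\Omega\cap E^s$ and $T\Omega\cap E^{cs}$, since $a_{-t}ga_t$ stays bounded as $t\to\infty$ for each of its elements $g$. Thus $J^\perp$ is bounded along the geodesic from $\omega'$ to $\omega$, and so it vanishes there.

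At a frame $xg$ on this geodesic, $Dg\zeta$ is a stable vector whose Jacobi field is tangent to the plane. It is then a multiple of $U^-$, and hence so is $\zeta$. The last claim follows because $Du_sU^-$ has a nonzero $U^+$-component.
\end{proof}

Let $\mu$ be an ergodic $P$-invariant measure on $\Omega$ with support $Y$. At almost every point an invariant subbundle is the sum of its intersections with the Oseledets spaces. In particular $TY=T^s\oplus T^c\oplus T^u$, where $T^*=TY\cap E^*$.

\begin{lem}\label{gap}
Let $T'\subset TY$ be a measurable subbundle that is invariant under $a_t$ and along almost every orbit of $u_s$. If $-1$ is not a Lyapunov exponent of $TY/T'$, then $Du_sT^s_x\subset T^s_{xu_s}+T'_{xu_s}$ for almost every $(x,s)$.
\end{lem}

\begin{proof}
Use a metric for which $E^s,E^c,E^u$ are orthogonal, and write $TY/T'=\bar E^s\oplus\bar E^{cu}$. The bundle $\bar E^{cu}$ is $u_s$-invariant, because $E^{cu}$ consists of the vectors that stay bounded in the past. Let $\beta(x,s):\bar E^s_x\to\bar E^{cu}_{xu_s}$ be the off-diagonal block of $Du_s$. For $|s|\le1$ we write $u_s=a_tu_{\pm1}a_{-t}$ with $e^{-t}=|s|$ and obtain
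\[
\|\beta(x,s)\|\le C\|Da_t|_{\bar E^s_x}\|.
\]
This is at most $C|s|$ by \eqref{rates}, and by hypothesis it is $o(|s|)$ for almost every $x$.

Fix a typical $x$ and $\zeta\in\bar E^s_x$. Let $\varphi(s)\in \bar E^{cu}_x$ be the pullback of the $\bar E^{cu}$-component of $Du_s\zeta$. Then $\varphi(s')-\varphi(s)$ is obtained by applying $Du_{-s'}\beta(xu_s,s'-s)$ to the stable component of $Du_s\zeta$. So $\varphi$, which is defined almost everywhere, extends to a locally Lipschitz function whose derivative vanishes almost everywhere. Thus $\varphi=\varphi(0)=0$.
\end{proof}

\subsection{Entropy}\label{subsec:entropy}
Let $\nu$ be an ergodic measure for $a_t$ on $F_m$ with entropy $h(\nu)$, and choose $\tau>0$ so that $f=a_\tau$ is ergodic. By Ledrappier and Young \cite[Section 3.1 and Corollary 5.3]{LY} there is a measurable partition $\cP$ with the following properties: almost every atom $\cP(x)$ is a bounded neighborhood of $x$ in $W^s(x)$, the partitions $f^n\cP$ increase to the partition into points, and $H_\nu(f^n\cP\mid\cP)=n\tau h(\nu)$.

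\begin{lem}\label{entropy}
Suppose that a simply connected nilpotent group $V$ acts on $\supp\nu$, preserves $\nu$, and is generated by pointwise independent smooth vector fields. Suppose that $(xv)a_t=(xa_t)\delta_t(v)$, where $\delta_t$ is a group of expanding automorphisms of $V$ with determinant $e^{\lambda t}$. Then $h(\nu)\ge\lambda$.
\end{lem}

\begin{proof}
Let $\mathcal B$ be a Bowen ball of small radius for the time interval $[0,T]$, and let $O$ be a small neighborhood of $1$ in $V$. If $zv,zv'\in\mathcal B$ with $v,v'\in O$, then by continuity $\delta_t(v^{-1}v')$ stays close to $1$ for $0\le t\le T$. Thus $\{v\in O:zv\in\mathcal B\}$ has Haar measure at most $Ce^{-\lambda T}$. Integrating in $z$ gives $\nu(\mathcal B)\le Ce^{-\lambda T}$, and we conclude by the Brin--Katok formula \cite{BK}.
\end{proof}

\section{Homogeneity to infinite order}\label{sec:formal}

Let $S$ be a rank one symmetric space of maximal curvature $-1$, let $G$ be its isometry group, and let $\fk g=\fk k\oplus\fk p$ be the Cartan decomposition at a point $o$, with involution $\theta$. We fix an orthonormal pair in $\fk p$ tangent to a hyperbolic plane. This identifies $\fk l$ with a subalgebra of $\fk g$ in such a way that the pair is $(A,B)$. Let $Z\subset G$ be the stabilizer of the pair. We put
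\[
\fk g_j=\{a:[a,A]=ja\},\qquad \fk n=\fk g_1\oplus\fk g_2,\qquad \fk n^-=\fk g_{-1}\oplus\fk g_{-2}.
\]
Recall that $\fk k\cap\fk g_0$ acts irreducibly on $\fk g_1$, that $[\fk g_1,\fk g_1]=\fk g_2$, and that $[w,\theta w]$ is a nonzero multiple of $A$ for $0\ne w\in\fk g_1$.

Let $F_S\cong F_{\dim S}$ be the bundle of linear isometric embeddings $x:\fk p\to T_pM$. It projects to $F_2$ by $x\mapsto(x(A),x(B))$, and $Z$ acts on it. Each $a\in\fk g$ defines a smooth field $\hat a$ on $F_S$. For $a\in\fk p$ it generates parallel transport in the direction $x(a)$, and for $a\in\fk k$ it generates $x\mapsto x\circ e^{t\ad a}$. We use these fields to regard $\fk g$ as a subspace of each $T_xF_S$.

\begin{prop}\label{formal}
Let $\mu$ be an ergodic $P$-invariant measure on $\Omega$ with support $Y$. There are a space $S$ as above and a compact set $\Lambda\subset F_S$, invariant under $P$ and $Z$ and projecting onto $Y$, with the following properties.
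\begin{enumerate}
\item The fields $\hat a$ are sections of $T\Lambda$, and $[\hat a,\hat b]=\widehat{[a,b]}$ on $\Lambda$.
\item Over $\mu$-almost every point, $T\Lambda\cap E^s=\fk n^-$.
\item If $\mu$ is $L$-invariant then $T\Lambda=\fk g$ over $\mu$-almost every point.
\end{enumerate}
\end{prop}

We will need an algebraic lemma.

\begin{lem}\label{algebra}
Let $\fk f=\bigoplus_{j\in\mathbb Z}\fk f_j$ be a finite-dimensional real Lie algebra with $\fk f_j=\{a:[a,A]=ja\}$ and $\fk f_0=\R A\oplus\fk m$, where $e^{t\ad m}$ is bounded for each $m\in\fk m$. Suppose that $\fk f_{-1}\ne0$ and that $(\ad w)^2$ is injective on $\fk f_{-1}$ for some $w\in\fk f_1$. Then the spaces $\fk f_j$, $j\ne0$, generate a simple ideal of real rank one. This ideal contains an element $A'$ such that $A-A'$ is central and lies in $\fk m$.
\end{lem}

\begin{proof}
The radical $\fk r$ is graded. For $a\in\fk r_{-1}$, the map $\ad[w,a]$ is nilpotent because $[w,a]\in[\fk f,\fk r]$, and semisimple because $[w,a]\in\fk f_0$. So it is zero, and $a=0$. Thus $\fk r_{-1}=0$.

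Choose a Levi subalgebra $\fk s$ invariant under $\ad A$ \cite{Mo}. Then $\fk s_{-1}\neq0$, and the grading of $\fk s$ is given by a hyperbolic element $A'\in\fk s$. If $cA+m\in\fk s_0$ is any hyperbolic element of $\fk s$ then $\ad m$ has real spectrum on $\fk f$, so $m$ is central. It follows that $A-A'$ is a central element of $\fk m$ and that $\fk s$ has real rank one. Hence $\fk s$ has a single noncompact simple factor. This factor contains a copy of $\fk{sl}_2$ with weights $-1,0,1$. Since $\fk r_{-1}=0$, the representation theory of this copy gives $\fk r=\fk r_0$. All nonzero weight spaces therefore lie in the noncompact factor and generate it. The subalgebra that they generate is normalized by $\fk f_0$, so it is an ideal.
\end{proof}

\begin{proof}[Proof of Proposition \ref{formal}]
Call a subset of $Y$ \emph{large} if it is nonempty, relatively open, and $a_t$-invariant. A large set is dense and has full measure. It contains the $u_s$-orbit of each of its backward recurrent points, since $xu_sa_{-t}=xa_{-t}u_{se^{-t}}$. An invariant upper semicontinuous function with values in $\mathbb N$ is constant on some large set. We will pass to smaller large sets without further comment.

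\emph{Step 1: a bundle of frames.} Choose a large set $Y^\circ$ on which $\dim TY$ and $k=\dim D(e_0)$ are constant. Consider the frames $(e_0,\dots,e_k)$ such that $(e_0,e_1)\in Y^\circ$ and $e_1,\dots,e_k$ span $D(e_0)$. They form a smooth $a_t$-invariant principal $O(k-1)$-bundle. Among its smooth invariant principal subbundles over large sets, choose one, $\pi:Q\to Y^\circ$, whose closed structure group $C_0$ is minimal. Then
\begin{equation}\label{constant}
\parbox{0.82\textwidth}{every smooth $a_t$-invariant $C_0$-equivariant map from $Q$ to a finite-dimensional representation of $C_0$ is constant.}
\end{equation}
Indeed, by ergodicity such a map takes values in a single orbit, so a level set is again a smooth invariant principal subbundle. By using orthogonal projections we can also apply \eqref{constant} to maps into Grassmannians.

Since $Q$ is locally a product, $d\pi:TQ\to TY$ is onto and its kernel is tangent to the fibers. We equip $Q$ with the $C_0$-invariant lift of $\mu$.

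\emph{Step 2: a Lie algebra.} A vector $\zeta\in TQ$ with zero projection to $TF_1$ satisfies $\nabla_\zeta e_i\in D(e_0)$, because $D$ is a smooth function of $e_0$. Such vectors are therefore given by a subspace $\fk m\subset\fk{so}(k)$, which is constant by \eqref{constant}. Next put
\[
\Delta^\pm=\{\zeta\in TQ: J_\zeta\in D(e_0),\ \nabla_\zeta e_0=\pm J_\zeta,\ \langle\nabla_\zeta e_i,e_j\rangle=0\text{ for }i,j\ge1\}.
\]
If $\zeta$ satisfies the first two conditions, then $J=e^{\pm t}w$ with $w$ parallel, and $\langle\nabla e_i,e_j\rangle$ is constant in $t$ by \eqref{jacobi} and Lemma \ref{extremal}(1). Thus $\Delta^\pm$ is invariant, and by Lemma \ref{extremal}(2) it contains the Oseledets space of $TQ$ with exponent $\pm1$. The map sending $\zeta$ to the coordinates of $J_\zeta$ is injective on $\Delta^\pm$, and its image $W^\pm\subset\R^k$ is constant by \eqref{constant}. So each $w\in W^\pm$ defines a smooth section $\xi^\pm_w$ of weight $\pm1$. One of these sections, which we call $\xi^+$, is the lift of $U^+$.

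Let $\fk f$ be the Lie algebra generated by $A$, $\fk m$, and the fields $\xi_w^\pm$. It is graded by weight and is a union of finite-dimensional $C_0$-invariant subspaces. By recurrence, a field of weight $j$ lies almost everywhere in the Oseledets space of exponent $j$. On a finite-dimensional $C_0$-invariant space of fields of one weight, the kernel of evaluation is constant by \eqref{constant}, and hence zero. It follows that $\fk f$ is finite-dimensional and that evaluation is injective on $\fk f$ over a large set. It also follows that
\[
\fk f_0=\R A\oplus\fk m,\qquad \fk f_{\pm1}=\{\xi^\pm_w:w\in W^\pm\}.
\]
Projecting to $TM$ gives $[m,\xi^\pm_w]=\xi^\pm_{mw}$ for $m\in\fk m$. So $e^{t\ad m}$ is bounded on the generators, and therefore on $\fk f$.

\emph{Step 3: simplicity.} Lemma \ref{entropy} gives $h(\mu)\ge1$, so the conditional measures on $\cP$ are not point masses. There is then a typical $x$ with a second point $y\in Y\cap W^s(x)$. At times when $xa_t\to x$, the directions from $xa_t$ to $ya_t$ accumulate on a vector of $T^s_x$. Thus $T^s\ne0$. By Lemma \ref{two ends} and Lemma \ref{gap} with $T'=0$, the exponent $-1$ occurs in $TY$. Hence $\fk f_{-1}\ne0$.

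Over a segment of a $u_s$-orbit in $Y^\circ$ the bundle $Q$ is a manifold to which $\xi^+$ is tangent. Along an integral curve of $\xi^+$ we have
\begin{equation}\label{lie derivative}
\frac{d}{ds}\,Du_{-s}\,d\pi(\xi)=Du_{-s}\,d\pi[\xi^+,\xi]\qquad(\xi\in\fk f).
\end{equation}
Suppose that $\xi\in\fk f_{-1}$ and $d\pi[\xi^+,\xi]=-2cA$. Then $d\pi(\xi)-cU^-$ is a $u_s$-invariant section of $E^s$, and Lemma \ref{two ends} gives
\begin{equation}\label{partner}
d\pi(\xi)=cU^-.
\end{equation}
An element of $\fk f_0$ that commutes with $\xi^+$ is an element of $\fk m$ that annihilates $e_1$, so it lies in $\ker d\pi$. By \eqref{partner} with $c=0$, the map $(\ad\xi^+)^2$ is injective on $\fk f_{-1}$.

Let $\fk g\ni A'$ be the simple ideal given by Lemma \ref{algebra}. Then $\fk f$ is the sum of $\fk g$ and its centralizer, and the centralizer lies in $\ker d\pi$. Choose a Cartan involution $\theta$ with $\theta A'=-A'$. After conjugating it by $e^{t\ad A'}$ we can assume that $\xi^-=-\theta\xi^+$ satisfies $[\xi^+,\xi^-]=-2A'$. Then $d\pi(\xi^-)=U^-$ by \eqref{partner}. We take $S$ to be the symmetric space of $\fk g$ with $|A'|=1$, and we identify $\fk l$ with the span of $A',\xi^+,\xi^-$.

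\emph{Step 4: the stable directions.} The bundle $T'=d\pi(\fk g)=d\pi(\fk f)$ is well defined on $Y^\circ$ and is $a_t$-invariant. It is $u_s$-invariant by \eqref{lie derivative}. It contains $\fk l$, $T^c$, and all vectors of exponent $-1$. By Lemma \ref{gap}, for typical $(x,s)$ the map $Du_s$ induces a linear map
\[
T^s_x\longrightarrow (T^s+T')/(T^s+T^c+\fk l).
\]
The target has dimension $\dim\fk n-1$, and by Lemma \ref{two ends} the kernel has dimension at most one. Thus $\dim T^s\le\dim\fk n^-$, and so
\begin{equation}\label{stable part}
T^s=d\pi(\fk n^-).
\end{equation}
If $\mu$ is $L$-invariant then rotation by the angle $\pi$ exchanges $T^s$ and $T^u$. In that case a dimension count gives $TY=T'$.

\emph{Step 5: the map to $F_S$.} The algebra $\fk k$ is generated by $\fk k\cap\fk g_0\subset\fk m$ and $\xi^+-\xi^-$. These fields project to zero in $TM$, so all of $\fk k$ does. For $q\in Q$ define $\iota_q:\fk p\to TM$ by $\iota_q(v)=J_{v(q)}$, and put $II(v,w)=\nabla_v\,\iota(w)$. Since $[\fk p,\fk p]\subset\fk k$, the form $II$ is symmetric. For $c\in\fk k$ we have
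\[
\nabla_c\,\iota(v)=\iota([c,v]),\qquad \nabla_c\,II(v,w)=II([c,v],w)+II(v,[c,w]).
\]
So the tensors on which $II$ vanishes throughout $Q$ form a $\fk k$-submodule of $\mathrm{Sym}^2\fk p$. This submodule contains $A'\otimes A'$, since $\iota(A')=e_0$. The connected isotropy group is transitive on the unit sphere of $\fk p$, and hence $II=0$. The same argument applies to $\langle\iota v,\iota w\rangle-\langle v,w\rangle$. Thus $\iota$ is a smooth map $Q\to F_S$ that carries each $a\in\fk g$ to $\hat a$. It commutes with $a_t$, because $A-A'$ is central and projects to zero in $TM$.

Let $\Lambda$ be the closure of $\iota(Q)Z$. It is invariant under $Z$ and $a_t$. It is also invariant under the flow of $\hat U^+$, since a dense set of points of $Y^\circ$ have their $u_s$-orbits in $Y^\circ$. Pulling functions back by $\iota$ gives (1), and \eqref{stable part} gives (2). Finally, $C_0$ acts on $\fk g$ by automorphisms that fix $\fk l$ and preserve $\fk k$, so it acts through $Z$. Hence over $Y^\circ$ the set $\Lambda$ is a smooth principal $Z$-bundle. The kernel of $T\Lambda\to TY$ there lies in $\fk g$, and (3) follows from Step 4.
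\end{proof}

\section{Invariant measures}\label{sec:measures}

For a symmetric submanifold $M'$, let $\Omega(M')\subset\Omega$ be the compact $L$-invariant set of frames tangent to it. This section is devoted to the following theorem.

\begin{thm}\label{measures}
Every ergodic $P$-invariant measure $\mu$ on $\Omega$ is carried by $\Omega(M')$ for some symmetric submanifold $M'$.
\end{thm}

We fix $S$ and $\Lambda$ as in Proposition \ref{formal}. Since $P$ is amenable, $\mu$ lifts to an ergodic $P$-invariant measure $\nu$ on $\Lambda$. We put $N=\exp\fk n$, $N^-=\exp\fk n^-$, and $\delta_t(g)=a_{-t}ga_t$. Thus $\delta_t$ multiplies $\fk g_j$ by $e^{jt}$.

\subsection{An approximate action}
For $g=\exp a$ near $1$ we write $|g|=|a|$, and we let $x*g$ be the image of $x$ under the time one map of $\hat a$. The notation $O(r^\infty)$ indicates a quantity bounded by $C_mr^m$ for every $m$.

\begin{lem}\label{approximate}
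The following hold uniformly for $x\in\Lambda$ and $g,h$ near $1$.
\begin{enumerate}
\item If a smooth function $f$ vanishes on $\Lambda$ then $f(x*g)=O(|g|^\infty)$.
\item $d((x*g)*h,\,x*gh)=O((|g|+|h|)^\infty)$.
\item If $h=\exp b$ and $x*\exp(tb)\in\Lambda$ for $0\le t\le1$, then
\[
d((x*g)*h,\,(x*h)*h^{-1}gh)=O(|g|^\infty).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The Taylor series of $f((x*\exp a)*\exp b)$ at $a=b=0$ is $(e^{\hat a}e^{\hat b}f)(x)$. By Proposition \ref{formal}(1), $a\mapsto\hat a$ is a representation of $\fk g$ on the smooth functions on $\Lambda$. This gives (1), and with the Baker--Campbell--Hausdorff formula it gives (2).

For (3) let $h_t=\exp(tb)$ and $\gamma(t)=(x*h_t)*h_t^{-1}gh_t$. For $x'\in\Lambda$ the maps $(x'*h_s)*h_s^{-1}g'h_s$ and $(x'*g')*h_s$ have the same Taylor series in $(s,g')$. Differentiating at $s=0$ gives $\gamma'=\hat b(\gamma)+O(|g|^\infty)$, and we apply Gronwall's inequality.
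\end{proof}

We iterate (3) along the frame flow and use that $a_t$ has Lipschitz constant at most exponential in $|t|$. This gives $\kappa>0$ such that for all $m$ and $x\in\Lambda$,
\begin{equation}\label{shadow}
d\big((x*g)a_T,\,(xa_T)*\delta_Tg\big)\le C_m\sup_t e^{\kappa|T-t|}|\delta_tg|^m .
\end{equation}
Here $t$ runs between $0$ and $T$, and $\delta_tg$ must stay near $1$ for these $t$. In particular, for $n\in N^-$ the limit
\[
\Phi(x,n)=\lim_{t\to\infty}\big((xa_t)*\delta_tn\big)a_{-t}
\]
exists, is continuous, lies in $W^s(x)$, and satisfies
\begin{equation}\label{Phi}
\Phi(x,n)a_t=\Phi(xa_t,\delta_tn),\qquad d(\Phi(x,n),x*n)=O(|n|^\infty).
\end{equation}
Distinct orbits of $a_t$ cannot approach each other faster than every exponential, and the same holds for $\delta_t$ on $N^-$. It follows that $\Phi(x,\cdot)$ is injective, and that $\Phi(\Phi(x,n),n')=\Phi(x,nn')$ whenever $\Phi(x,n)\in\Lambda$. By considering the time at which $|\delta_tn|$ reaches a fixed small value, we also see that $\Phi(x,\cdot)$ is proper as a map into $W^s(x)$.

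\begin{lem}\label{coordinates}
\begin{enumerate}
\item Suppose that $T_x\Lambda=\fk g$. For $y\in\Lambda$ at small distance $r$ from $x$ there is $g$ with $|g|\le Cr$ and $d(y,x*g)=O(r^\infty)$.
\item For $\nu$-almost every $x$ we have $\Lambda\cap W^s(x)\subset\Phi(x,N^-)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) let $x*g$ be a closest point to $y$ of this form. Suppose that $d(y,x*g)\ge r^m$ for a fixed $m$ along a sequence with $r\to0$. The directions from $x*g$ to $y$ accumulate on a unit vector orthogonal to $\fk g$. By Lemma \ref{approximate}(1) this vector lies in $T_x\Lambda$, a contradiction.

For (2) fix a compact set $\cK_0$ of positive measure on which $T\Lambda\cap E^s=\fk n^-$. We repeat the argument with $x\in\cK_0$, $y\in\Lambda\cap W^s_{loc}(x)$, and $g\in N^-$. By \eqref{Phi} the limiting direction now lies in $E^s$ as well, and it is orthogonal to $\fk n^-$. So the conclusion of (1) holds with $g\in N^-$, uniformly on $\cK_0$.

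A typical $x$ visits $\cK_0$ at times $t_i$ with $t_i+1\le t_{i+1}\le2t_i$. For $y\in\Lambda\cap W^s(x)$ we obtain $n_i\in N^-$ with $|n_i|\le Ce^{-t_i}$ such that $d(ya_{t_i},xa_{t_i}*n_i)$ is superexponentially small in $t_i$. By \eqref{shadow} the sequence $\delta_{-t_i}n_i$ has superexponentially small increments. Let $n$ be its limit. The orbits of $y$ and $\Phi(x,n)$ are superexponentially close at the times $t_i$, so $y=\Phi(x,n)$.
\end{proof}

\subsection{Drift}
For a measure $\nu'$ on $\Lambda$, let $\fk v(\nu')$ be the subalgebra of all $w\in\fk n$ with $\int\hat wf\,d\nu'=0$ for every smooth $f$. These are the elements whose flows preserve $\nu'$. The algebra $\fk v=\fk v(\nu)$ is graded and contains $U^+$, and $V=\exp\fk v$ acts on $\supp\nu$.

Let $\nu_x$ be the ergodic components of $\nu$ for this action. For almost every $x$, all continuous $f$, and all $\varphi\in C_c(V)$,
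\begin{equation}\label{ergodic}
\int_Vf(x\,\delta_rv)\varphi(v)\,dv\longrightarrow\int f\,d\nu_x\int_V\varphi\,dv\qquad(r\to\infty).
\end{equation}
This is clear for invariant functions and coboundaries, and it extends by the maximal inequality of \cite{Ca}. We have $\fk v(\nu_{xa_t})=\delta_t\fk v(\nu_x)$. By recurrence $\fk v(\nu_x)$ is almost surely graded, so by ergodicity it is constant, and therefore it equals $\fk v$. We fix a compact set $\cK\subset\supp\nu$ with $\nu(\cK)>0.99$ on which $\fk v(\nu_x)=\fk v$, the map $x\mapsto\nu_x$ is continuous, and \eqref{ergodic} is uniform for each $f$ and $\varphi$.

Let $G^-$ be the normalizer of $N^-$ and let $\fk c$ be a graded complement of $\fk v$ in $\fk n$. For $g$ in the open set $NG^-$ define $\chi(g)\in\fk c$ by $g\in V\exp(\chi(g))G^-$. The map $\chi$ commutes with $\delta_t$.

\begin{lem}\label{drift}
Let $z_i\to1$ be elements of $Z$ that commute with $V$. There do not exist $x_i\in\cK$, $y_i\in\cK z_i$, $g_i\in G$, $r_i\to\infty$, and $\sigma>0$ such that
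\begin{enumerate}
\item $d(y_i,x_i*g_i)=O((e^{-r_i})^\infty)$;
\item $|\delta_{-t}g_i|\le e^{-\sigma r_i}$ for $0\le t\le(1+\sigma)r_i$;
\item the maps $p_i(v)=\chi(g_i\,\delta_{r_i}v)$ converge, uniformly near $1\in V$, to a nonzero polynomial map $p$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that these exist. Then $p(1)=0$, and we can assume that $x_i$ and $y_i$ converge to $z\in\cK$. For $v$ near $1$ let $\psi_i(v)$ be the $V$-factor of $(\delta_{-r_i}g_i)v$. Since $\delta_{-r_i}g_i\to1$, the maps $\psi_i$ converge to the identity in $C^1$. We claim that
\begin{equation}\label{parallel}
d\big(y_i\,\delta_{r_i}v,\ (x_i\,\delta_{r_i}\psi_i(v))*\exp p(v)\big)\le C|p(v)|^2+o(1)
\end{equation}
uniformly near $1$.

We drop the index $i$ and put $T=(1+\sigma)r$. Write
\[
(\delta_{-T}g)(\delta_{-\sigma r}v)=(\delta_{-\sigma r}\psi(v))\,g',\qquad g'=\exp(\delta_{-T}p_i(v))\,b,\quad b\in G^-.
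\]
All elements appearing here have size $O(e^{-\sigma r})$. We apply \eqref{shadow} backward for time $T$, and then Lemma \ref{approximate}(2). Up to a superexponentially small error this gives
\[
(ya_{-T})\,\delta_{-\sigma r}v=\big((xa_{-T})\,\delta_{-\sigma r}\psi(v)\big)*g'.
\]
The base point on the right lies in $\supp\nu$. For $0\le t\le T$ we have $|\delta_tg'|\le C(e^{t-T}|p_i(v)|+e^{-\sigma r})$, and $\delta_Tg'\to\exp p(v)$. We now apply \eqref{shadow} forward for time $T$, with $m\ge\max\{2,\kappa\}$ and $m\sigma>\kappa(1+\sigma)$. This proves \eqref{parallel}.

Evaluate a smooth function $f$ at the two points in \eqref{parallel} and integrate against $\varphi(v)$. We use \eqref{ergodic} to let $i\to\infty$, and then concentrate $\varphi$ at a point $v$. The result is
\[
\Big|\int\big(f(x*\exp p(v))-f(x)\big)\,d\nu_z(x)\Big|\le C_f|p(v)|^2.
\]
Let $v\to1$ through points with $p(v)\ne0$, in such a way that $p(v)/|p(v)|$ converges to some $w\in\fk c$. Then $\int\hat wf\,d\nu_z=0$ for all $f$. This contradicts $\fk v(\nu_z)=\fk v$.
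\end{proof}

\subsection{Invariance under a simple group}
We first apply Lemma \ref{drift} to pairs of points on a stable manifold.

\begin{lem}\label{simple}
There is a $\theta$-invariant simple subalgebra $\fk h\supset\fk l$ with $\fk h\cap\fk n=\fk v$ whose flows preserve $\nu$.
\end{lem}

\begin{proof}
The closure of the $V$-orbit of the identity coset in $G/G^-=\p S$ is a topological sphere. Let $\fk f$ be the Lie algebra of its stabilizer, and let $V^-$ be the intersection of the stabilizer with $N^-$. Then $\fk f$ is graded and $\fk f\cap\fk n=\fk v$. The group $V^-$ is connected because it is invariant under $\delta_t$.

Let $x$ and $y\in W^s(x)$ be typical points. By Lemma \ref{coordinates}, $y=\Phi(x,n)$ for some $n\in N^-$. We claim that $n\in V^-$. If $\chi(nv)=0$ for all $v\in V$ near $1$ then, since this function is rational in $v$, the element $n$ maps the sphere into itself and hence onto itself.

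So suppose that $\chi(nv)$ does not vanish identically. Let $m_j$ be the order of vanishing at $1$ of its $\fk g_j$-component, measured with respect to the dilations $\delta_t$. Since $\delta_t\chi(n\,\delta_{-t}v)=\chi((\delta_tn)v)\to0$, we have $m=\min_j m_j/j>1$. As $\nu(\cK)>1/2$, there are $t_i\to\infty$ for which $x_i=xa_{t_i}$ and $y_i=ya_{t_i}$ both lie in $\cK$. Put $g_i=\delta_{t_i}n$ and $r_i=(1-1/m)t_i$. Then
\[
\chi(g_i\,\delta_{r_i}v)=\delta_{t_i}\chi(n\,\delta_{-t_i/m}v)
\]
converges to a nonzero polynomial. Condition (1) of Lemma \ref{drift} holds by \eqref{Phi}, and condition (2) holds for large $i$ with $\sigma=1/(3m-3)$. This contradiction proves the claim.

Let $\lambda$ and $\lambda^-$ be the sums of the absolute values of the weights of $V$ and $V^-$. Lemma \ref{entropy} gives $h(\nu)\ge\lambda$. For an upper bound take $f=a_\tau$ and $\cP$ as in Section \ref{subsec:entropy}, and let $\eta_x$ be the image of Haar measure on $V^-$ under $\Phi(x,\cdot)$. By the claim, $\eta_y=\eta_x$ for almost every $y$ in almost every atom $\cP(x)$. The number $c(x)=\eta_x(\cP(x))$ is positive and finite, and by \eqref{Phi}
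\[
0\le-\log\frac{\eta_x((f^n\cP)(x))}{c(x)}=n\tau\lambda^-+\log c(x)-\log c(f^{-n}x).
\]
A coboundary that is bounded below has integral zero, so this expression has integral $n\tau\lambda^-$. Jensen's inequality on each atom now gives $n\tau h(\nu)=H_\nu(f^n\cP\mid\cP)\le n\tau\lambda^-$. Equality for all $n$ forces the conditional measure on $\cP(x)$ to be the normalized restriction of $\eta_x$.

In particular $V^-$ is nontrivial. By the representation theory of $\fk l$, the map $(\ad U^+)^{2j}$ is injective on $\fk g_{-j}$. Thus $\fk f_{-1}\ne0$ and Lemma \ref{algebra} applies. It shows that the Lie algebras of $V$ and $V^-$ generate a simple algebra $\fk h$ of real rank one. Hence $\lambda^-=\lambda$, and equality holds above. It follows that $\Phi$ restricts to an action of $V^-$ on $\supp\nu$ along whose orbits the conditional measures are Haar measures. So this action preserves $\nu$, and by \eqref{Phi} it is generated by the fields $\hat w$. Therefore all flows of $\fk h$ preserve $\nu$.

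Finally let $0\ne w\in\fk h_1$. Choose $w'\in\fk h_{-1}$ such that $[w,w']$ is the grading element of $\fk h$, and choose $c$ with $[w,c\theta w]=A$. Then $(\ad w)^2$ annihilates $w'-c\theta w$, so $w'=c\theta w$. Thus $\fk h$ is $\theta$-invariant and contains $\fk l$.
\end{proof}

\subsection{Closing the orbit}
Let $H$ be the simply connected group with Lie algebra $\fk h$. It acts on $\supp\nu$. Let $\fk z$ be the centralizer of $\fk h$ in $\fk g$, and put $Z_0=\exp\fk z\subset Z$. Write $\fk g=\fk h\oplus\fk z\oplus\fk q$ with $\fk q$ invariant under $\fk h$, and take $\fk c=\fk q\cap\fk n$. Since $\mu$ is now known to be $L$-invariant, $T_x\Lambda=\fk g$ for $\nu$-almost every $x$.

\begin{proof}[Proof of Theorem \ref{measures}]
We first show that some orbit of $H\times Z_0$ has positive measure. Suppose that none does. Fix a small ball $O$ about $1$ in $H$. Let $\cK_1$ be the set of $x$ such that $xh\in\cK$ for at least nine tenths of the $h\in O$. Then $\nu(\cK_1)>0$. So there are $x\in\cK_1$ with $T_x\Lambda=\fk g$ and points $y\in\cK_1$, arbitrarily close to $x$, that are not in the orbit of $x$.

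For such a $y$, minimize $r=d(x,yk)>0$ over $k$ in a small compact neighborhood of $1$ in $H\times Z_0$. Lemma \ref{coordinates} gives $yk=x*(\exp(w)k')$ up to an error $O(r^\infty)$, where $w\in\fk q$ and $k'\in H\times Z_0$ have size $O(r)$. Then $y'=ykk'^{-1}$ is within $O(r^\infty)$ of $x*\exp w$, and minimality gives $|w|\ge r/C$. We have $y'=yh'z$, where $h'\in H$ and $z\in Z_0$ tend to $1$ as $y\to x$.

Every nonzero $\fk h$-submodule of $\fk q$ has negative weights. By analyticity and compactness there is thus $c>0$, independent of $w$, such that the $\fk n^-$-component of $\Ad(h^{-1})w$ has norm at least $c|w|$ for half of the $h\in O$. When $y$ is close to $x$, one of these $h$ also satisfies $xh\in\cK$ and $y'h\in\cK z$. We move both points by $h$ and use Lemma \ref{approximate}(3). Letting $y\to x$, we obtain $x_i\in\cK$, $y_i\in\cK z_i$, and nonzero $w_i\to0$ in $\fk q$ with
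\[
d(y_i,x_i*\exp w_i)=O(|w_i|^\infty),\qquad |[U^+,w_i]|\ge|w_i|/C .
\]

Choose $r_i\to\infty$ so that the polynomial
\[
v\longmapsto\Ad((\delta_{r_i}v)^{-1})w_i=\delta_{r_i}\big(\Ad(v^{-1})\delta_{-r_i}w_i\big)
\]
has supremum one on the unit ball of $V$. Restricting it to $v=\exp(sU^+)$ gives $|(\ad U^+)^lw_i|\le Ce^{-lr_i}$. Hence $|w_i|\le Ce^{-r_i}$, and the $\fk g_{-j}$-component of $w_i$ is $O(e^{-2jr_i})$ for $j=1,2$. Thus $g_i=\exp w_i$ satisfies conditions (1) and (2) of Lemma \ref{drift} for large $i$, with $\sigma=1/3$. A subsequence of the polynomials converges to a nonzero polynomial $p$. Since $\delta_{-r_i}w_i\to0$, it takes values in $\fk q\cap\fk n=\fk c$. Therefore $\chi(g_i\,\delta_{r_i}v)\to p(v)$, which contradicts Lemma \ref{drift}.

By ergodicity $\nu$ is now carried by one orbit $x(H\times Z_0)$. Let $S'\subset S$ be the symmetric subspace through $o$ defined by $\fk h$. Since $\fk h\cap\fk k$ fixes base points, sending $ho$ to the base point of $xh$ defines a map $\phi:S'\to M$. It takes unit speed geodesics to unit speed geodesics, so it is a totally geodesic isometric immersion.

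The group $Z_0$ acts trivially on $\fk h\cap\fk p$. Restricting frames to $\fk h\cap\fk p$ therefore turns $\nu$ into an invariant measure on the orbit of $\phi$ under the identity component of $\mathrm{Isom}(S')$. So the stabilizer $\Gamma'$ of $\phi$ is a lattice. It acts freely because $\phi$ is an immersion. Geodesic loops in $M'=\Gamma'\backslash S'$ map to geodesic loops in $M$, so $M'$ has positive injectivity radius. Having finite volume, it is compact. Thus $M'$ is a symmetric submanifold, and $\mu$ is carried by $\Omega(M')$.
\end{proof}

\section{The main theorems}\label{sec:main}

To deduce Theorem \ref{planes} we must show that planes are repelled by totally geodesic submanifolds that do not contain them. For a complete totally geodesic submanifold $\Sigma\subset X$ and a $2$-frame $x$ on $X$, let $d_\Sigma(x)$ be the distance from $x$ to the set of $2$-frames tangent to $\Sigma$.

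\begin{lem}\label{repel}
There are $\tau,\alpha>0$ depending only on $M$ such that if $x$ is tangent to a hyperbolic plane and $0<d_\Sigma(x)\le e^{-\tau}$, then
\[
\int_0^1d_\Sigma(xu_sa_\tau)^{-\alpha}\,ds\le\tfrac12\,d_\Sigma(x)^{-\alpha}.
\]
\end{lem}

\begin{proof}
The flows $u_s$ and $a_t$ preserve the frames tangent to $\Sigma$. So there is $\kappa_0>0$ with
\begin{equation}\label{crude}
d_\Sigma(xu_sa_\tau)\ge e^{-\kappa_0\tau}d_\Sigma(x)\qquad(0\le s\le1,\ \tau\ge1).
\end{equation}
Put $\beta=e^{-2\kappa_0}/4$. We claim that there is $0<c<1$ such that, for all large $\tau$, we have $d_\Sigma(xu_sa_\tau)\ge ce^\tau d_\Sigma(x)$ outside a set of $s$ of measure $\beta$. With $\alpha=2/\tau$ the integral is then at most $(c^{-2/\tau}e^{-2}+1/4)\,d_\Sigma(x)^{-\alpha}$, which proves the lemma for large $\tau$.

If the claim fails, there are three exceptional values $s_1,s_2,s_3$ at mutual distance at least $\beta/3$. In upper half-plane coordinates on the plane, the corresponding base points are $s_j+ie^{-\tau}$. They are at mutual distance at least $2\tau-C$, where constants now depend on $\beta$ but not on $c$ or $\tau$. By Hessian comparison, $f=\sinh\mathrm{dist}(\cdot,\Sigma)$ satisfies $f''\ge f$ along geodesics. So the midpoints of the sides of this triangle are within $Cc\,d_\Sigma(x)$ of $\Sigma$.

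These midpoints range over a compact family of noncollinear triples. The frame $x$ is recovered from them by smooth geodesic constructions. The same constructions, applied to their projections to $\Sigma$, produce a frame tangent to $\Sigma$. Thus $d_\Sigma(x)\le Cc\,d_\Sigma(x)$, which is false for small $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{planes}]
For a function $f$ on $\Omega$ put $\mathcal Af(x)=\int_0^1f(xu_sa_\tau)\,ds$. For a symmetric submanifold $M'$ define $\Psi_{M'}:\Omega\to[0,\infty]$ by
\[
\Psi_{M'}(x)=\sum_\Sigma\big(d_\Sigma(\tilde x)^{-\alpha}-e^{\alpha\tau}\big)_+ .
\]
Here $\tilde x$ is a lift of $x$, and $\Sigma$ runs over the lifts of $M'$ to $X$, which form a uniformly locally finite family. The function $\Psi_{M'}$ is continuous, and it is infinite exactly on $\Omega(M')$. Lemma \ref{repel} and \eqref{crude} give $\mathcal A\Psi_{M'}\le\frac12\Psi_{M'}+C(M')$. Hence $\limsup_n\mathcal A^n\Psi_{M'}(x)\le2C(M')$ for $x\notin\Omega(M')$.

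A lift $\Sigma$ is determined by its stabilizer in $\pi_1(M)$, which is finitely generated. So there are countably many sets $\Omega(M')$, say $\Omega(M_1),\Omega(M_2),\dots$. Suppose that no finite number of them cover $\Omega$. Choose $x_i\in\Omega$ outside the first $i$ of them, and let $\mu_i$ be a limit of the measures $f\mapsto\frac1n\sum_{l<n}\mathcal A^lf(x_i)$. Let $\mu$ be a limit of the $\mu_i$. By lower semicontinuity $\int\Psi_{M_j}\,d\mu\le2C(M_j)$, so $\mu(\Omega(M_j))=0$ for every $j$.

We can write $\mathcal A^lf(x)=\int f(xu_sa_{l\tau})\varphi_l(s)\,ds$, where $\varphi_l$ is the convolution of $1_{[0,1]}$ with a probability measure. Composing $f$ with $u_r$ translates $\varphi_l$ by $re^{-l\tau}$, so $\mu$ is $u_r$-invariant. It is also $\mathcal A$-invariant, and hence $a_\tau$-invariant. Averaging over $a_t$ for $0\le t\le\tau$ gives a $P$-invariant measure for which every $\Omega(M_j)$ is null. Its ergodic decomposition contradicts Theorem \ref{measures}.

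Finitely many $\Omega(M_j)$ therefore cover $\Omega$. A hyperbolic plane that is tangent to $M_j$ at one point lies in $M_j$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{closures}]
In a closed rank one locally symmetric manifold the closure of a totally geodesic plane is a closed totally geodesic immersed submanifold \cite{Ra,Pa}. Together with Theorem \ref{planes} this gives the first claim, and with it the claim about dense planes.

Now let $M'$ be a closed totally geodesic submanifold of constant curvature $-1$. By Theorem \ref{planes} and Baire's theorem, an open set of the $2$-planes in a tangent space of $M'$ are tangent to a single lift of one of the finitely many $M_j$. Thus $M'$ lies in $M_j$. If infinitely many such $M'$ are maximal then some $M_j$ has the dimension of $M$, so $M$ is locally symmetric.
\end{proof}

It remains to relate hyperbolic planes to GH-densities. For $o\in X$ let $d_o(\xi,\eta)=e^{-(\xi|\eta)_o}$ be the Bourdon metric on $\p X$, where $(\xi|\eta)_o$ is the Gromov product \cite{Bo95}. Its cross-ratios do not depend on $o$. The link between such metrics and the Gehring--Hayman property was studied in \cite{RSZ}.

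\begin{proof}[Proof of Theorem \ref{dichotomy}]
Suppose that $M$ contains a symmetric submanifold. Then $X$ contains a hyperbolic plane, through a point $o$ say. Given $b$, fix a closed arc in the ideal boundary of this plane that avoids the basepoint of $b$. On the corresponding arc of the circle of radius $r$ about $o$ we have $b\ge r-C$. The $\rho_{\e,b}$-length of this arc is then at most $Ce^{(1-\e)r}$. The geodesic between its endpoints passes within bounded distance of $o$, so its $\rho_{\e,b}$-length is bounded below. Thus $\rho_{\e,b}$ is not a GH-density when $\e>1$.

Now suppose that $M$ contains no symmetric submanifold. By Theorem \ref{planes} it contains no hyperbolic plane. A theorem of Laakso \cite[Theorem 7.2]{TW} gives two possibilities. Either $d_o^\e$ is biLipschitz to a metric for some $\e>1$, or there are maps $f_n:[-n,n]\to\p X$ and constants $c_n>0$ with
\[
\big|c_nd_o(f_n(s),f_n(t))-|s-t|\big|\le1/n .
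\]
In the second case we compose $f_n$ with deck transformations so that the images of $0,1,2$ converge to distinct points. A subsequence then converges on $\mathbb Q$ to a map that preserves cross-ratios, and this extends to a M\"obius embedding of $\p\Hy^2$. By Bourdon's theorem \cite[Theorem 0.1]{Bo96} it is the boundary map of an isometric embedding $\Hy^2\to X$, a contradiction. So the first possibility holds.

For $p\in X$ put $r=e^{-|op|}$, and let $\omega$ be the endpoint of a ray from $o$ through $p$. With uniform constants,
\[
d_p(\xi,\eta)\asymp\frac{r\,d_o(\xi,\eta)}{(r+d_o(\xi,\omega))(r+d_o(\eta,\omega))}.
\]
Thus $d_p^\e$ is comparable to the sphericalization at $\omega$ of a metric comparable to $r^{-\e}d_o^\e$. By \cite[Section 3.B]{BHX} it is biLipschitz to a metric, with a constant independent of $p$.

Let $\rho$ be $\e$-Harnack, let $\gamma$ be a geodesic, and let $\sigma$ be a rectifiable curve with the same endpoints. If $\gamma$ has length at most $2$ then the Harnack inequality already gives $\ell_\rho(\gamma)\le C\ell_\rho(\sigma)$. Otherwise we divide $\gamma$ into segments with lengths in $[1,2]$. We divide $\sigma$ into consecutive subcurves whose endpoints have the division points as their nearest points on $\gamma$.

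Consider one segment $\gamma'$, with midpoint $p$, and the corresponding subcurve $\sigma'$. Divide $\sigma'$ by points $z_0,\dots,z_l$ into pieces with lengths in $[1/2,1]$. Let $\xi_j$ be the endpoint of a ray from $p$ through $z_j$. Then $d_p(\xi_j,\xi_{j+1})\le Ce^{-|pz_j|}$. Comparison with $\Hy^2$ bounds the angle at $p$ between $z_0$ and $z_l$ from below, so $d_p(\xi_0,\xi_l)\ge1/C$. The triangle inequality for the metric comparable to $d_p^\e$ now gives $\sum_je^{-\e|pz_j|}\ge1/C$. Therefore
\[
\ell_\rho(\gamma')\le C\rho(p)\le C\rho(p)\int_{\sigma'}e^{-\e|pz|}\,ds\le C\ell_\rho(\sigma').
\]
Summing over the segments proves (1).
\end{proof}

\end{document}
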